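\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}
\usepackage{fullpage}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}
\allowdisplaybreaks[4]

\newcommand{\al}{\alpha}
\newcommand{\ld}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[Type II blow-up below the Joseph--Lundgren exponent]{Eternal solutions and type II blow-up for a semilinear parabolic equation below the Joseph--Lundgren exponent}
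\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{semilinear parabolic equation, type II blow-up, eternal solution, Joseph--Lundgren exponent}

\begin{document}

\begin{abstract}
We consider positive solutions of
\[ \p_t f-\De f=f^p \]
on $\R^n$, on bounded domains, and on complete manifolds with a lower Ricci bound. For every $n\ge4$ and every $p>\frac{n+1}{n-3}$, we construct solutions with smooth compactly supported data which blow up at a single prescribed point, faster than the self-similar rate. Hence the theorem of Matano and Merle, which excludes type II blow-up between the Sobolev and Joseph--Lundgren exponents, is false without radial symmetry. We determine the rates, and show that the singularity is modelled on a non-stationary eternal solution. The proof combines an expansion of arbitrarily high order with barriers and a finite-dimensional shooting argument.
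\end{abstract}
\maketitle

\section{Introduction}

Throughout, $(M,g)$ is a connected complete Riemannian manifold of dimension $n$ such that
\begin{equation}\label{e:ric}
\mathrm{Ric}\ge-(n-1)\kappa g
\end{equation}
for some $\kappa\ge0$, and $\Omega$ is either $M$ or a smooth bounded domain in $M$. The main examples are $\R^n$ and its balls. We are concerned with nonnegative solutions of
\begin{equation}\label{e:main}
\p_tf-\De f=f^p\quad\text{in }\Omega\times(0,T),\qquad f=0\quad\text{on }\p\Omega\times(0,T),
\end{equation}
where $p>1$ and the initial data are bounded. If the maximal existence time $T$ is finite, the blow-up is of \emph{type I} when
\begin{equation}\label{e:typeI}
\|f(\cdot,t)\|_\infty\le C(T-t)^{-\frac1{p-1}},
\end{equation}
and of \emph{type II} otherwise. Our purpose is to show that \eqref{e:typeI} fails in a range of exponents where it is known to hold for radial solutions.

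We begin with the known results. They involve the Sobolev and Joseph--Lundgren exponents
\[
p_S(n)=\begin{cases}+\infty,&n\le2,\\ \frac{n+2}{n-2},&n\ge3,\end{cases}
\qquad
p_{JL}(n)=\begin{cases}+\infty,&n\le10,\\ 1+\frac4{n-4-2\sqrt{n-1}},&n\ge11.\end{cases}
\]

For $p<p_S(n)$, Giga and Kohn \cite{GK87} proved \eqref{e:typeI} on $\R^n$ and on convex domains. By Pol\'a\v cik--Quittner--Souplet \cite{PQS07}, the bound follows in every smooth Euclidean domain once positive eternal solutions are excluded, and Quittner \cite{Q21} established this Liouville theorem for all $p<p_S(n)$. On manifolds satisfying \eqref{e:ric}, estimates of Li--Yau type have been obtained in parts of the subcritical range by J.~Li \cite{L91}, Castorina--Catino--Mantegazza \cite{CCM23} and Chen--Du--Ma \cite{CDM26}, and recently by Song and Wu \cite{SW26}, who allow a variable coefficient. Such estimates give $\p_tf\ge\de f^p-Cf$, and \eqref{e:typeI} follows by integration. For $p=p_S(n)$ and $n\ge7$, Wang and Wei \cite{WW21} proved \eqref{e:typeI} for nonnegative solutions on $\R^n$.

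For $p>p_S(n)$ the Liouville theorem is false. Nevertheless, Matano and Merle \cite{MM04} proved that \eqref{e:typeI} still holds for \emph{radial} solutions if
\begin{equation}\label{e:MM}
p_S(n)<p<p_{JL}(n),
\end{equation}
in a ball and, under mild assumptions, in $\R^n$; see also \cite{MM09,Mi11}. The upper limit is sharp in the radial class. Type II solutions were found by Herrero and Vel\'azquez \cite{HV94} for $p>p_{JL}(n)$ and by Seki \cite{Se18} for $p=p_{JL}(n)$. Nonradial ones, again above $p_{JL}(n)$, were constructed by Collot \cite{C17} and Collot--Merle--Rapha\"el \cite{CMR20}.

The argument of Matano and Merle counts intersections of radial functions, and it is a long-standing question whether the symmetry is needed; see \cite{QS19} for background. As far as we know, type II blow-up in the range \eqref{e:MM} has been obtained only when $p$ equals the Sobolev exponent of a lower dimension. Del Pino, Musso and Wei \cite{DMW21} treated $p=\frac{n+1}{n-3}$, $n\ge7$, in special non-convex domains, with blow-up on a circle in the boundary. Del Pino, Lai, Musso, Wei and Zhou \cite{DLMWZ} treated $p=3$, $5\le n\le7$, with concentration along a shrinking sphere. In all of these constructions, the singularity is formed by a concentrating steady state.

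\

Our first result shows that type II blow-up occurs for every exponent above $p_S(n-1)$, whatever the geometry of $\Omega$.

\begin{thm}\label{thm:main1}
Suppose that
\[ n\ge4,\qquad p>\frac{n+1}{n-3}. \]
There is a constant $\mu>0$, depending only on $p$, with the following property. Let $o\in\Omega$, and let $j\ge2$ and $k$ be integers such that
\begin{equation}\label{e:jk}
j<\frac k\mu<2j-1.
\end{equation}
Then there is a nonnegative $f_0\in C_c^\infty(\Omega)$ for which the solution of \eqref{e:main} blows up at a finite time $T$, only at the point $o$, and
\begin{equation}\label{e:rate}
C^{-1}(T-t)^{-\frac{k}{j\mu}\cdot\frac1{p-1}}\le\|f(\cdot,t)\|_\infty\le C(T-t)^{-\frac{k}{j\mu}\cdot\frac1{p-1}}
\end{equation}
for $0\le t<T$. In particular, the blow-up is of type II.
\end{thm}

\begin{rmk}
We have $\frac{n+1}{n-3}<p_{JL}(n)$ for all $n\ge4$. For instance, in a ball of $\R^4$ and for any $p>5$, every radial blow-up is of type I, while Theorem~\ref{thm:main1} gives positive solutions of type II. The ratios $k/(j\mu)$ allowed by \eqref{e:jk} are dense in $(1,2)$.
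\end{rmk}

To describe the singularity, set $\al=\frac1{p-1}$ and $q=2k/\mu$, and let $m$ be the least integer with $p>p_S(m)$. Then $3\le m\le n-1$. We write normal coordinates at $o$ as $x=(x',z)\in\R^m\times\R^{n-m}$.

\begin{thm}\label{thm:main2}
There are a bounded positive self-similar profile $\Phi$ on $\R^m$, and a bounded positive eternal solution $V$ on $\R^m\times\R$ which tends to zero uniformly as $t\to-\infty$, such that the solution in Theorem~\ref{thm:main1} has the following properties.
\begin{itemize}
\item[(1)] As $t\to T$, locally uniformly in $\R^n$,
\[ (T-t)^\al f\big(\sqrt{T-t}\,x,\,t\big)\to\Phi(x'). \]
\item[(2)] As $z_0\to0$ in $\R^{n-m}\setminus\{0\}$, with $\ld=|z_0|^{q/2}$, locally uniformly in $\R^n\times\R$,
\[ \ld^{2\al}f\big(\ld x',\,z_0+\ld z,\,T-|z_0|^{2j}+\ld^2t\big)\to V(x',t). \]
\item[(3)] Near $o$ we have $f(x,t)\le C(|x'|^2+|z|^q)^{-\al}$ for all $t<T$.
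\end{itemize}
\end{thm}

\begin{rmk}
For radial solutions, type II blow-up corresponds to a singular limit in self-similar variables \cite{MM09}. By (1), this characterization also fails without symmetry.
\end{rmk}

If the data are not required to decay, a much softer argument reaches all supercritical exponents.

\begin{thm}\label{thm:main3}
Suppose that $n\ge3$ and $p>p_S(n)$. Then \eqref{e:main} on $\R^n$ has a positive solution with bounded initial data whose blow-up is of type II.
\end{thm}

\begin{rmk}
When $p\le p_S(n-1)$, the peaks of the solution in Theorem~\ref{thm:main3} escape to spatial infinity. We do not know whether a positive solution can have a type II singularity at a finite point for $p_S(n)<p<p_S(n-1)$.
\end{rmk}

The mechanism behind Theorem~\ref{thm:main1} is as follows. In dimension $m$, Galaktionov and V\'azquez \cite{GV97} observed that certain self-similar solutions are singular for one instant only. A solution slightly below such a solution reaches a high but finite peak. This is the behaviour of the homoclinic solutions of Fila and Yanagida \cite{FY11}, and our $V$ is of this kind. We place one such peak on each slice $\{z=\text{const}\}$, and tune its \emph{time} and its \emph{height} independently. The slice peaks at time $T-|z|^{2j}$, with height of order $|z|^{-\al q}$. Thus a peak travels towards $z=0$ and grows without bound. The condition $q>2j$ makes the growth faster than \eqref{e:typeI}. The condition $q<4j-2$ makes the peak so fast that diffusion between slices is negligible. Together they are \eqref{e:jk}.

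The closest earlier construction is that of Merle, Rapha\"el and Szeftel \cite{MRS20}. They extend a three-dimensional self-similar profile to $\R^4$, delay the blow-up on the slices $z\ne0$, and obtain type I blow-up. Type II singularities with a smooth cylindrical limit are known in mean curvature flow, from the degenerate neckpinches of Angenent and Vel\'azquez \cite{AV97}. Our shooting argument follows the scheme of \cite{HV94,BK94,MZ97}. Apart from linear theory, the only result we quote in the proofs is the existence of $\Phi$.

\

Section~\ref{s:profile} collects the facts on $\Phi$ and constructs $V$. An approximate solution is built in Section~\ref{s:approx}, and three families of barriers in Section~\ref{s:pointwise}. These give the a priori estimates of Section~\ref{s:apriori}. The theorems are proved in Section~\ref{s:proof}.

\section{Self-similar profile and eternal solution}\label{s:profile}

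In this section we work in $\R^m$ and assume
\begin{equation}\label{e:pm}
m\ge3,\qquad p_S(m)<p<p_{JL}(m).
\end{equation}
The integer $m$ of Theorem~\ref{thm:main2} satisfies \eqref{e:pm}. Indeed, either $m=3$, or $p\le1+\frac4{m-3}<p_{JL}(m)$. Set $\jb y=(1+|y|^2)^{1/2}$ and
\[
L^{p-1}=2\al(m-2-2\al),\qquad \cA=\De_y-\tfrac12y\cdot\n_y-\al .
\]
The function $L|x'|^{-2\al}$ is the singular steady state. We recall the following result of Lepin \cite{Le88,Le90}; see also \cite{T87,BQ89} and the account in \cite{GV97}.

\begin{thm}\label{thm:profile}
Under \eqref{e:pm}, there is a smooth positive radial function $\Phi$ on $\R^m$ such that
\[
\cA\Phi+\Phi^p=0,\qquad \lim_{|y|\to\infty}|y|^{2\al}\Phi(y)=\ell\in(0,L).
\]
\end{thm}

These are the profiles having an even number of intersections with the singular steady state. We fix one of them. Then
\[ W(x',t)=(-t)^{-\al}\Phi\big(x'/\sqrt{-t}\big) \]
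solves the equation for $t<0$, and is comparable to $(|t|+|x'|^2)^{-\al}$.

Let $\rho=e^{-|y|^2/4}$. The operator $\cL=\cA+p\Phi^{p-1}$ is self-adjoint on $L^2_\rho(\R^m)$, is bounded above, and has compact resolvent. Let $\mu$ be its largest eigenvalue and $\psi>0$ a corresponding eigenfunction. Since $\cL\Phi=(p-1)\Phi^p$, we have $\mu>0$. This is the constant in Theorem~\ref{thm:main1}. Denote by $\cS$ the algebra of smooth functions on $\R^m$ whose derivatives of every order have at most polynomial growth.

\begin{lem}\label{lem:linear}
The following statements hold.
\begin{itemize}
\item[(1)] $|\n^i\Phi|\le C_i\jb y^{-2\al-i}$ for all $i$, and $\Phi^a\in\cS$ for all $a\in\R$.
\item[(2)] If $b\in\R$, $U\in H^1_\rho$ and $(\cL+b)U\in\cS$, then $U\in\cS$.
\item[(3)] $c\jb y^{-2\al-2\mu-1}\le\psi\le C\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
Rescale the backward parabolic cylinder of radius $\jb y/2$ at $(y,-1)$ to unit size. The rescaled $W$ lies between two positive constants, so interior estimates give (1).

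An integration by parts shows
\[
\int|y|^2\phi^2\rho\le16\int|\n\phi|^2\rho+4m\int\phi^2\rho .
\]
Hence, for large $R$, the form of $-(\cL+b)$ is coercive on functions supported in $\{|y|\ge R\}$. The comparison principle therefore holds there for $H^1_\rho$ functions. Moreover,
\[
(\cL+b)|y|^a=\big(b-\al-\tfrac a2+o(1)\big)|y|^a\qquad\text{as }|y|\to\infty .
\]
In (2), comparison with $C|y|^a$ for large $a$ bounds $|U|$ by a polynomial. Elliptic estimates on balls of radius $\jb y^{-1}$ then bound its derivatives. For (3), take $b=-\mu$. Then $|y|^{-2\al}$ is a supersolution and $|y|^{-2\al-2\mu-1}$ is a subsolution near infinity.
\end{proof}

On any manifold, a positive function $Z^{-\al}$ is a supersolution of $\p_tf-\De f=f^p$ if and only if
\begin{equation}\label{e:Z}
\p_tZ-\De Z+(\al+1)\frac{|\n Z|^2}Z+\frac1\al\le0 .
\end{equation}
This inequality is preserved when a positive constant is added to $Z$, which is the concave truncation of \cite{BCMR96}. We use it to construct $V$. Compare \cite{FY11}; we include a proof because we need the precise estimates.

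\begin{lem}\label{lem:V}
There is a positive solution $V$ of $\p_tV-\De V=V^p$ on $\R^m\times\R$ with $V\le C\jb{x'}^{-2\al}$, such that the function $v$ defined by
\[
V(x',t)=(-t)^{-\al}v\big(x'/\sqrt{-t},-\log(-t)\big),\qquad t<0,
\]
solves $\p_sv=\cA v+v^p$ and has the following properties.
\begin{itemize}
\item[(1)] $v<\Phi$, and $v$ is comparable to $(\jb y^2+e^s)^{-\al}$ on $\R^m\times\R$.
\item[(2)] The first and second derivatives of $v$ in $(y,s)$ are bounded by $Cv$.
\item[(3)] $|v-\Phi+e^{\mu s}\psi|\le Ce^{2\mu s}\psi$ for all sufficiently negative $s$.
\end{itemize}
\end{lem}

\begin{proof}
Let $w=\Phi-a(s)\psi$ with $a>0$ small. By Lemma~\ref{lem:linear}(3), $w\ge\Phi/2$ and
\[
\p_sw-\cA w-w^p=(\mu a-a')\psi-\big[w^p-\Phi^p+p\Phi^{p-1}a\psi\big],
\]
where the bracket lies in $[0,C'a^2\psi]$. For very negative $s$, the choice $a=e^{\mu s}$ gives a subsolution, and $a=e^{\mu s}-C'\mu^{-1}e^{2\mu s}$ gives a larger supersolution. Solve the Cauchy problem from time $t=-i$ with the subsolution as data, and let $i\to\infty$. We obtain a solution $V$ on $t\le-t_*$, for some $t_*>1$, which satisfies (3) and $W/2\le V<W$. By comparison it continues to all $t<0$, with $V<W$.

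The function $W-V$ is a positive supersolution of the heat equation, so it has a positive lower bound on $\overline B_1\times[-t_*,0)$. On the parabolic boundary of this cylinder $W$ is bounded. Hence $V\le(W^{1-p}+c)^{-\al}$ on that boundary for some $c>0$. By \eqref{e:Z} and comparison, the same bound holds inside. Thus
\[
V\le C(1+|t|+|x'|^2)^{-\al}\qquad\text{for }t<0.
\]
The matching lower bound follows from $V\ge W/2$ for $t\le-t_*$, and from $V(t)\ge e^{(t+t_*)\De}V(-t_*)$ afterwards. This proves (1). Rescaled interior estimates give
\[
|\n^i\p_t^lV|\le C(1+|t|+|x'|^2)^{-\al-\frac i2-l}\qquad\text{for }t<0,
\]
which implies (2).

Finally, since $\ell<L$,
\[
V(x',0)\le\min\{C,\ell|x'|^{-2\al}\}\le L(|x'|^2+c')^{-\al}
\]
for some $c'>0$. The last function is a stationary supersolution by \eqref{e:Z}. So $V$ exists for all $t\ge0$ and stays below it.
\end{proof}

\section{Approximate solution}\label{s:approx}

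We now work under the assumptions of Theorem~\ref{thm:main1}. We translate time so that the solution starts at $t_0<0$ and blows up at time $0$. Condition \eqref{e:jk} reads $2j<q<4j-2$. Set
\[
\nu=\frac12\min\Big\{\frac1q,\ \frac{2j-1}q-\frac12\Big\}\in\Big(0,\frac18\Big),
\]
and
\[
q_1=q-3\de,\qquad q_2=q-2\de,\qquad q_3=q+\de,\qquad \om=\frac{2\mu\de}{q_2}.
\]
We fix $\de>0$ so small that
\begin{equation}\label{e:delta}
q_1>2j,\qquad\frac{q_3}{q_1}\le\frac{10}9,\qquad
\min\Big\{\frac1{q_3},\frac{2j-1}{q_3}-\frac12\Big\}\ge\nu,\qquad 3\om+\de<\frac\nu2 .
\end{equation}
A large number $N$ will be fixed in \eqref{e:N}, and $|t_0|$ is chosen small last. The constants $C,c$ are independent of $t_0$. The symbol $o(1)$ denotes a quantity tending to zero as $t\to0$, uniformly in the region considered.

In normal coordinates $x=(x',z)$ at $o$, define
\[
\si=-t-|z|^{2j},\qquad y=\frac{x'}{\sqrt\si},\qquad \eta=\frac{|z|^{2k}}{\si^\mu}=\Big(\frac{|z|^q}\si\Big)^\mu ,
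\]
the last two where $\si>0$. Thus $\si$ is the time left before the slice through $z$ peaks. For $i=1,2,3$, let
\[
D_i=\big\{(x,t):\ t_0\le t<0,\ \ \si\ge|z|^{q_i},\ \ |y|\le|\log\si|\big\},\qquad
\Gamma=D_3\cap\{\si\le|z|^{q_1}\}.
\]
Then $D_1\subset D_2\subset D_3=D_1\cup\Gamma$, and the parts of these sets with $t\le t_1<0$ are compact. On $D_3$ we have $0<\si\le|t|$ and
\begin{equation}\label{e:small}
|z|\le\si^\nu,\qquad |z|^{2j-1}\le\si^{\frac12+\nu}.
\end{equation}
Moreover $\eta\le\si^\om$ on $D_2$, while $\eta\ge\si^{3\mu\de/q_1}\ge\si^{5\om/3}$ on $\Gamma$. Since $|y|\le|\log\si|$, Lemma~\ref{lem:linear}(3) gives
\begin{equation}\label{e:eta}
\si^{7\om/4}=o(1)\,\eta\psi\qquad\text{on }\Gamma .
\end{equation}

In the variables $(y,z,\si)$, the coordinate vector fields of $(x,t)$ become
\begin{equation}\label{e:fields}
\frac\p{\p t}=-\mathcal D,\qquad \frac\p{\p x'_i}=\si^{-\frac12}\p_{y_i},\qquad
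\frac\p{\p z_i}=\p_{z_i}-2j|z|^{2j-2}z_i\mathcal D,
\end{equation}
where $\mathcal D=\p_\si-\frac1{2\si}y\cdot\n_y$. For $w=w(y,z,\si)$, it follows that
\begin{equation}\label{e:operator}
\si^{\al+1}(\p_t-\De)(\si^{-\al}w)=-\si\p_\si w-\cA w-\cP w,
\end{equation}
where $\cP w=\si^{\al+1}(\De-\De_{x'})(\si^{-\al}w)$. Here $\De$ is the Laplacian of $g$. It differs from the Euclidean one by $\sum A^{il}\p_i\p_l+\sum A^i\p_i$, with smooth coefficients $A^{il}=O(|x|^2)$ and $A^i=O(|x|)$.

Let $[w]$ be the sum of the absolute values of $w$ and of its first and second derivatives along $\p_{y_i}$, $\sqrt\si\,\p_{z_i}$ and $\si\p_\si$. By \eqref{e:small} and \eqref{e:fields},
\begin{equation}\label{e:P}
|\cP w-\si\De_zw|\le C\si^\nu|\log\si|^C[w]\le\si^{\nu/2}[w]\qquad\text{on }D_3,
\end{equation}
where $\De_z$ is taken at fixed $(y,\si)$.

\begin{lem}\label{lem:approx}
For every $N>0$ there is a smooth function $F$, independent of $t_0$, such that on $D_2$, for $|t_0|$ small,
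\begin{equation}\label{e:F}
|\si^\al F-\Phi+\eta\psi|\le\si^{7\om/4},
\end{equation}
and the error $E=\p_tF-\De F-F^p$ satisfies
\begin{equation}\label{e:E}
|E|+\sqrt\si\,|\n E|+\si|\p_tE|\le\si^{N-\al}.
\end{equation}
Moreover, $\si^\al F=(1+o(1))\Phi$ and $\sqrt\si\,|\n F|+\si|\p_tF|\le C\si^{-\al}$ on $D_2$.
\end{lem}

\begin{proof}
By a monomial we mean a function
\[
z^\beta\si^b(\log\si)^lU(y),
\]
where $\beta$ is a multi-index, $b\in\R$, $l\ge0$ is an integer and $U\in\cS$. Its weight is $b+|\beta|/q_2$. Let $\cM_a$ be the space of finite sums of monomials of weight at least $a$. Then $\cM_a\cM_{a'}\subset\cM_{a+a'}$, and every element of $\cM_a$ is $O(\si^a|\log\si|^C)$ on $D_2$. Since $k$ is an integer, $\eta\psi\in\cM_\om$.

We first show that $\mathcal K=-\si\p_\si-\cL$ maps $\cM_a$ onto itself. If $P$ is a polynomial with coefficients in $\cS$, then
\[
\mathcal K\big(z^\beta\si^bP(\log\si)\big)=-z^\beta\si^b\big(P'+(\cL+b)P\big)(\log\si).
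\]
By Lemma~\ref{lem:linear}(2) and the Fredholm alternative, $\cS$ is the direct sum of $\ker(\cL+b)$ and its orthogonal complement in $\cS$, on which $\cL+b$ is bijective. We solve $P'+(\cL+b)P=\widetilde P$ on the kernel by integration, and on the complement by descending induction on the degree. This proves the claim.

Fix an integer $J$ with $J\om\ge N+2$. Let $\cP_J$ be obtained from $\cP$ by replacing $A^{il}$ and $A^i$ with their Taylor polynomials of degree $J$. By \eqref{e:delta} and \eqref{e:fields}, the operator $\p/\p x'_i$ lowers weights by at most $\frac12$, the operator $\p/\p z_i$ lowers them by at most $\frac12-\nu$, and multiplication by a coordinate $x_i$ raises them by at least $\nu$. Therefore
\[
\cP_J\cM_a\subset\cM_{a+2\nu}\subset\cM_{a+2\om}.
\]
For $w\in\cM_\om$, put
\[
G(w)=\sum_{i=2}^J\binom pi\Phi^{p-i}w^i,\qquad
\mathcal E(w)=\mathcal Kw-G(w)-\cP_J(\Phi+w).
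\]
Take $w_1=-\eta\psi$. Then $\mathcal Kw_1=0$, so $\mathcal E(w_1)\in\cM_{2\om}$. Suppose $i\ge2$ and $\mathcal E(w_{i-1})\in\cM_{i\om}$. Choose $\phi\in\cM_{i\om}$ with $\mathcal K\phi=-\mathcal E(w_{i-1})$, and set $w_i=w_{i-1}+\phi$. Then
\[
\mathcal E(w_i)=G(w_{i-1})-G(w_i)-\cP_J\phi\in\cM_{(i+1)\om}.
\]

Define $F=\si^{-\al}(\Phi+w_J)$. Since $w_J-w_1\in\cM_{2\om}$, we obtain \eqref{e:F}. Also $w_J/\Phi\in\cM_\om$, so $\si^\al F=(1+o(1))\Phi$. By \eqref{e:operator}, $\si^{\al+1}E$ is the sum of $\mathcal E(w_J)$ and two Taylor remainders, one from the power $p$ and one from the metric. All three are $O(\si^{J\om}|\log\si|^C)$. The same bound holds after applying $\sqrt\si\,\p/\p x_i$ or $\si\,\p/\p t$, since these operators do not lower weights. This proves \eqref{e:E}. The bound on the derivatives of $F$ follows in the same way, using Lemma~\ref{lem:linear}(1).
\end{proof}

\section{Pointwise differential inequalities}\label{s:pointwise}

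We need barriers for three purposes: to pass through the peak, to control errors, and to bound the solution in the remaining region.

For $\theta>0$, set
\[
v_\theta=v\Big(y,\log\frac{\theta|z|^q}\si\Big),\qquad
S_\theta^\pm=\si^{-\al}(1\mp\xi)v_\theta,\qquad \xi=|z|^{2\om q_3},
\]
with the convention $v_\theta=\Phi$ at $z=0$.

\begin{lem}\label{lem:S}
Fix $\theta>0$. For $|t|$ small, $S^+_\theta$ is a supersolution and $S^-_\theta$ is a subsolution of the equation in $\Gamma$. Moreover,
\begin{equation}\label{e:match}
\si^\al(S^\pm_\theta-F)=\big(1-\theta^\mu+o(1)\big)\eta\psi\qquad\text{on }\Gamma\cap D_2.
\end{equation}
\end{lem}

\begin{proof}
On $\Gamma$ we have $\si^{1/q_1}\le|z|\le\si^{1/q_3}$. Hence
\[
\si^{3\om}\le\xi\le\si^{2\om},\qquad \frac\si{|z|^2}\le\si^{1/2},\qquad \frac{|z|^q}\si\le\si^{-\de/q_3}.
\]
Put $w=(1\mp\xi)v_\theta$. Since $-\si\p_\si v_\theta-\cA v_\theta=v_\theta^p$, formula \eqref{e:operator} gives
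\[
\si^{\al+1}\big((\p_t-\De)S^\pm_\theta-(S^\pm_\theta)^p\big)=\pm\big(p-1+o(1)\big)\xi v_\theta^p-\cP w .
\]
By Lemma~\ref{lem:V}(1), $v_\theta^{p-1}\ge\si^\de$, so $\xi v_\theta^p\ge\si^{3\om+\de}v_\theta$. By Lemma~\ref{lem:V}(2) and \eqref{e:P}, $|\cP w|\le C\si^{\nu/2}v_\theta$. The first term dominates by \eqref{e:delta}. Finally, \eqref{e:match} follows from Lemma~\ref{lem:V}(3), \eqref{e:F} and \eqref{e:eta}.
\end{proof}

Set $C_0=\max\Phi+2$ and $\Lambda=pC_0^{p-1}$. For $X=(X',X'')\in\R^m\times\R^{n-m}$, let
\[
\cL_n=\De_X-\tfrac12X\cdot\n_X-\al+p\Phi^{p-1}(X').
\]
This operator is self-adjoint on $L^2_\rho(\R^n)$, where now $\rho=e^{-|X|^2/4}$. It is bounded above and has discrete spectrum. We fix $N\ge1$ such that
\begin{equation}\label{e:N}
\frac{2N}{q_3-2}\ge\Lambda+3,\qquad \frac{2N}{q_2-2}\cdot\frac\de{q_1}\ge2\om,\qquad -N\notin\operatorname{spec}\cL_n,
\end{equation}
and take $F$ from Lemma~\ref{lem:approx}. With $\zeta=z/\sqrt\si$ and $Y=(y,\zeta)$, define for $i=2,3$
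\[
B_i=\si^{N-\al}\big(\jb\zeta^{K_i}+e^{N\jb y}\big),\qquad K_i=\frac{2q_iN}{q_i-2}.
\]
The exponent $K_i$ is chosen so that
\begin{equation}\label{e:K}
\si^N|\zeta|^{K_i}=\Big(\frac{|z|^{q_i}}\si\Big)^{\frac{2N}{q_i-2}}.
\end{equation}
Consequently,
\begin{align}
\si^\al B_i&\ge1&&\text{where }\si=|z|^{q_i}\text{ or }|y|=|\log\si|,\label{e:Blarge}\\
\si^\al B_2&\le C\si^{2\om}+\si^Ne^{N\jb y}&&\text{on }D_1.\label{e:Bsmall}
\end{align}

\begin{lem}\label{lem:B}
There is $R>0$ such that, for $i=2,3$ and $|t_0|$ small,
\[
\Big(\p_t-\De-\frac\Lambda\si\Big)B_i\ge\frac{B_i}\si\qquad\text{on }D_i\cap\{|Y|\ge R\}.
\]
In particular, this holds for $B_3$ on $\Gamma$.
\end{lem}

\begin{proof}
Write $B_i=\si^{N-\al}b(Y)$. Since $[\si^Nb]\le C\si^Nb$, formulas \eqref{e:operator} and \eqref{e:P} give
\[
\si^{\al+1-N}(\p_t-\De)B_i=\big(\al-N+\tfrac12Y\cdot\n_Y-\De_Y\big)b+o(1)\,b .
\]
The operator in parentheses multiplies $\jb\zeta^{K_i}$ by $\al+\frac{2N}{q_i-2}+O(\jb\zeta^{-2})$. It multiplies $e^{N\jb y}$ by $\frac N2\jb y+O(1)$. By \eqref{e:N}, the first term on the right is at least $(\Lambda+3)b-C$. This is at least $(\Lambda+2)b$ for $|Y|\ge R$, if $R$ is large. On $\Gamma$ we have $|\zeta|\ge\si^{-1/4}\ge R$.
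\end{proof}

The last barrier uses $\ell<L$. Fix $\ell<L_1<L_2<L$, and then $R_0$ such that
\begin{equation}\label{e:R0}
\Phi(y)<L_1|y|^{-2\al}\quad\text{for }|y|\ge R_0/2,\qquad LR_0^{-2\al}\le1 .
\end{equation}
There is $c_0>0$ for which
\begin{equation}\label{e:c0}
v(y,s)\le L_1R_0^{-2\al}\qquad\text{whenever }|y|^2+2c_0e^s=R_0^2 .
\end{equation}
Indeed, $v\le Ce^{-\al s}$ gives the inequality for all $s$ above some $s_1$, independent of $c_0$. For $s\le s_1$ and $c_0$ small, $|y|$ is close to $R_0$, and we use $v<\Phi$ and \eqref{e:R0}.

Choose $Q\in C^2(M)$ which equals $|x'|^2+c_0|z|^q$ in a coordinate ball around $o$, is positive on $M\setminus\{o\}$, and is constant outside a compact set.

\begin{lem}\label{lem:U}
There is $C_1>0$ such that $\overline U=L_2\big((1-C_1t)Q\big)^{-\al}$ is a supersolution on $(M\setminus\{o\})\times[-C_1^{-1},0]$.
\end{lem}

\begin{proof}
Let $H=-\De Q+(\al+1)|\n Q|^2/Q$. By \eqref{e:Z}, we need
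\[
-C_1Q+(1-C_1t)H+L_2^{p-1}/\al\le0 .
\]
Since $q>2$,
\[
\limsup_{x\to o}H\le-2m+4(\al+1)=-L^{p-1}/\al .
\]
So the inequality holds in a punctured neighbourhood of $o$ which does not depend on $C_1$. Outside this neighbourhood, $H$ is bounded, $Q\ge c$ and $1\le1-C_1t\le2$. It suffices to take $C_1$ large.
\end{proof}

We define the \emph{core} by
\[
\mathcal C=\big\{(x,t):\ t_0\le t<0,\ \ |x'|^2+c_0|z|^q\le R_0^2\si\big\}.
\]
On $\mathcal C$ we have $|y|\le R_0$ and $|z|^{q_3}/\si\le C|z|^\de$. Hence $\mathcal C\subset D_3$, and by \eqref{e:K},
\begin{equation}\label{e:Bcore}
\si^\al B_3=o(1)\qquad\text{on }\mathcal C.
\end{equation}

\section{A priori estimates}\label{s:apriori}

Problem \eqref{e:main} is locally well posed for bounded continuous data, and a solution continues as long as it stays bounded. On noncompact $M$, the maximum principle for bounded subsolutions holds because of \eqref{e:ric}; see \cite{D83}. For local parabolic estimates we refer to \cite{Lie96}.

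We now also use the similarity variables centred at the blow-up point,
\[
X=\frac x{\sqrt{-t}},\qquad \tau=-\log(-t),\qquad\tau_0=-\log(-t_0).
\]
The set $\{|X|\le\tau/2\}$ is contained in $D_1$, and on it
\begin{equation}\label{e:zone}
\si=(-t)\big(1+O(e^{-\tau/2})\big),\qquad \si^\al B_2\le Ce^{-N\tau+N|X|}.
\end{equation}
Let $\mathcal H$ be the finite-dimensional space spanned by the eigenfunctions of $\cL_n$ with eigenvalue greater than $-N$. Let $\Pi$ be the orthogonal projection onto $\mathcal H$, and write $\|\cdot\|$ for the norm of $L^2_\rho(\R^n)$. By density, there is a linear map $\iota:\mathcal H\to C_c^\infty(\R^n)$ such that
\[
\Pi\iota d=d,\qquad \|(1-\Pi)\iota d\|\le\tfrac12\|d\|.
\]

By \eqref{e:Blarge}, we can choose a smooth function $0\le\chi_0\le1$, supported in the interior of the slice $D_2\cap\{t=t_0\}$, which equals $1$ at the points of that slice where $\si^\al B_2\le\frac12$. For $d\in\mathcal H$ with $\|d\|\le1$, let $f=f_d$ be the solution with initial data
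\begin{equation}\label{e:data}
f(x,t_0)=\chi_0(x)F(x,t_0)+|t_0|^{N-\al}(\iota d)\big(x/\sqrt{-t_0}\big).
\end{equation}
The second term is supported where $|X|\le C$, so its support does not meet $\Gamma$. For $|t_0|$ small, the data belong to $C_c^\infty(\Omega)$, vanish outside $D_2$, and satisfy
\begin{equation}\label{e:data2}
0\le f\le(1+o(1))\si^{-\al}\Phi,\qquad |f-F|\le CB_2\qquad\text{on }D_2\cap\{t=t_0\}.
\end{equation}

Fix a smooth function $\chi$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Set
\[
u(X,\tau)=(-t)^\al(f-F),\qquad \ep(X,\tau)=\chi(8|X|/\tau)\,u(X,\tau).
\]
For $t_1\in(t_0,0)$, we say that $f$ is \emph{trapped} on $[t_0,t_1]$ if it exists and is bounded on that interval and, for $t\le t_1$,
\begin{itemize}
\item[(T1)] $f\le C_0\si^{-\al}$ on $D_3$;
\item[(T2)] $\|\ep(\tau)\|\le2e^{-N\tau}$.
\end{itemize}
In the next two lemmas, the constants and the required smallness of $|t_0|$ do not depend on $d$ or $t_1$.

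\begin{lem}\label{lem:pointwise}
If $f$ is trapped on $[t_0,t_1]$, then for $t\le t_1$,
\begin{align}
|f-F|&\le CB_2&&\text{on }D_2,\label{e:est1}\\
f&\le S^+_{1/2}+CB_3&&\text{on }\Gamma,\label{e:est2}\\
f&\le\overline U&&\text{outside }\mathcal C,\label{e:est3}\\
f&\le(C_0-1)\si^{-\al}&&\text{on }D_3.\label{e:est4}
\end{align}
Moreover,
\begin{equation}\label{e:est5}
f\le CQ^{-\al},\qquad \|f(\cdot,t)\|_\infty\le C|t|^{-\frac{\al q}{2j}}.
\end{equation}
\end{lem}

\begin{proof}
\textbf{Step 1: the region before the peak.} By (T1), on $D_2$ we have
\begin{equation}\label{e:diff}
(\p_t-\De)(f-F)=h\,(f-F)-E,\qquad h=p\int_0^1\big(F+r(f-F)\big)^{p-1}dr\in\Big[0,\frac\Lambda\si\Big].
\end{equation}
Let $(x,t)$ be a point with $|Y|\le R$, and rescale the cylinder
\begin{equation}\label{e:cyl}
B(x,\sqrt{-t})\times[\max\{2t,t_0\},\,t]
\end{equation}
to unit radius. The local $L^2$--$L^\infty$ estimate, together with (T2), \eqref{e:E} and \eqref{e:data}, gives $|f-F|\le C\si^{N-\al}\le CB_2$ at $(x,t)$.

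The bound $|f-F|\le CB_2$ also holds on the lateral boundary of $D_2$, by (T1) and \eqref{e:Blarge}, and at $t=t_0$, by \eqref{e:data2}. Since $|E|\le B_2/\si$, Lemma~\ref{lem:B} and the maximum principle on $D_2\cap\{|Y|\ge R\}$ give \eqref{e:est1}.

\smallskip
\noindent\textbf{Step 2: the peak.} By Lemma~\ref{lem:S} and (T1), the function $\phi=f-S^+_{1/2}$ satisfies $(\p_t-\De)\phi\le\Lambda\phi/\si$ at the points of $\Gamma$ where it is positive. We check that $\phi\le CB_3$ on the parabolic boundary of $\Gamma$.

Where $\si=|z|^{q_3}$ or $|y|=|\log\si|$, this follows from (T1) and \eqref{e:Blarge}. Where $\si=|z|^{q_1}$, we combine \eqref{e:est1}, \eqref{e:Bsmall}, \eqref{e:match} and \eqref{e:eta} to get
\begin{equation}\label{e:inflow}
\si^\al\phi\le-\big(1-2^{-\mu}+o(1)\big)\eta\psi+C\si^Ne^{N\jb y}\le C\si^\al B_3 .
\end{equation}
At $t=t_0$ we have $f=\chi_0F\le S^+_{1/2}$ on $\Gamma\cap D_2$ by \eqref{e:match}, and $f=0$ on the rest of $\Gamma$. Lemma~\ref{lem:B} and the maximum principle now give \eqref{e:est2}.

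\smallskip
\noindent\textbf{Step 3: the exterior of the core.} On $\mathcal C\cap D_1$, both $\si^\al f$ and $v_{1/2}$ equal $\Phi+o(1)$, by \eqref{e:est1}, \eqref{e:Bsmall} and Lemma~\ref{lem:V}(3). On $\mathcal C\cap\Gamma$ we use \eqref{e:est2} and \eqref{e:Bcore}. In both cases,
\begin{equation}\label{e:core}
\si^\al f\le v_{1/2}+o(1)\qquad\text{on }\mathcal C.
\end{equation}
On the lateral boundary of $\mathcal C$ we have $Q=R_0^2\si$. This is the relation in \eqref{e:c0} with $e^s=|z|^q/(2\si)$. Hence
\[
f\le(L_1+o(1))Q^{-\al}<\overline U
\]
there. The same inequality holds at $t=t_0$ outside $\mathcal C$. Indeed, on $D_2\setminus\mathcal C$ we have $|z|^q=o(1)\si$, so $|y|\ge R_0/2$ and $Q=(1+o(1))|x'|^2$; we then apply \eqref{e:data2} and \eqref{e:R0}.

Extend $(f-\overline U)_+$ by zero to $\mathcal C$. By Lemma~\ref{lem:U}, the result is a bounded subsolution of a linear equation with bounded potential on $\Omega\times[t_0,t_1]$. It has zero initial and boundary values, so it vanishes. This is \eqref{e:est3}.

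\smallskip
\noindent\textbf{Step 4: conclusion.} On $\mathcal C$, \eqref{e:est4} follows from \eqref{e:core} and $v<\Phi$. On $D_3\setminus\mathcal C$, we have $\overline U\le L(R_0^2\si)^{-\al}\le\si^{-\al}$ by \eqref{e:R0}.

Estimates \eqref{e:est3} and \eqref{e:est4} show that $f$ is bounded away from $o$, and that
\[
f\le C(Q+\si_+)^{-\al}
\]
near $o$. If $|z|^{2j}\le|t|/2$, then $\si\ge|t|/2$. Otherwise $Q\ge c|t|^{q/(2j)}$. Since $q>2j$, this proves \eqref{e:est5}.
\end{proof}

Next we derive integral inequalities for
\[
I_+(\tau)=e^{2N\tau}\|\Pi\ep\|^2,\qquad I_-(\tau)=e^{2N\tau}\|(1-\Pi)\ep\|^2 .
\]
By \eqref{e:data}, $e^{N\tau_0}\Pi\ep(\tau_0)=d$ and $I_-(\tau_0)\le\frac14$.

\begin{lem}\label{lem:integral}
If $f$ is trapped on $[t_0,t_1]$, then on this interval $I_-\le\frac12$, and $I_+'>0$ whenever $I_+=1$.
\end{lem}

\begin{proof}
By \eqref{e:est1} and \eqref{e:zone}, $|u|\le Ce^{-N\tau+N|X|}$ for $|X|\le\tau/2$. In that region both $(-t)^\al f$ and $(-t)^\al F$ equal $\Phi(X')+O(e^{-c\tau})$. Therefore, after decreasing $c$,
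\[
|(-t)h-p\Phi^{p-1}(X')|\le Ce^{-c\tau}.
\]

For $|X|\le\tau/4$, rescale the cylinder \eqref{e:cyl} to unit radius. On it, the rescaled $F$ is uniformly Lipschitz. The rescaled $f$ is a uniformly bounded solution, with uniformly Lipschitz initial values if the cylinder reaches $t_0$. So the rescaled $h$ is uniformly H\"older continuous on a smaller cylinder. The Schauder estimates for \eqref{e:diff}, with \eqref{e:E} and \eqref{e:data}, give
\[
|u|+|\n_Xu|+|\n_X^2u|\le Ce^{-N\tau+N|X|}\qquad\text{for }|X|\le\tau/4 .
\]
In the same region, \eqref{e:diff} becomes
\[
\p_\tau u-\cL_nu=\big((-t)h-p\Phi^{p-1}\big)u+O(\tau^2e^{-\tau})\big(|\n_Xu|+|\n_X^2u|\big)-(-t)^{\al+1}E .
\]
The right-hand side is $O(e^{-(N+c)\tau+N|X|})$. The terms produced by the cut-off are $O(e^{-N\tau+N|X|})$ and are supported in $|X|\ge\tau/8$, so their norm is $O(e^{-c\tau^2})$. Since $e^{N|X|}\in L^2_\rho$, we conclude that
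\[
\|\p_\tau\ep-\cL_n\ep\|\le Ce^{-(N+c)\tau}.
\]
Let $\gamma>0$ be the distance from $-N$ to the spectrum of $\cL_n$. Taking inner products with $\Pi\ep$ and $(1-\Pi)\ep$, and using (T2), we obtain
\[
I_+'\ge2\gamma I_+-Ce^{-c\tau},\qquad I_-'\le-2\gamma I_-+Ce^{-c\tau}.
\]
Both assertions follow when $\tau_0$ is large.
\end{proof}

\section{Proof of Main Theorems}\label{s:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1} and Theorem~\ref{thm:main2}]
Fix $t_0$ so close to $0$ that the results of Section~\ref{s:apriori} apply.

\smallskip
\noindent\textbf{Step 1: choice of the data.} At $t=t_0$, conditions (T1) and (T2) hold strictly. As long as $f_d$ is trapped and $I_+\le1$, they remain strict by \eqref{e:est4} and Lemma~\ref{lem:integral}, and \eqref{e:est5} excludes blow-up before time $0$. So there are two possibilities. Either $f_d$ is trapped on $[t_0,t_1]$ for every $t_1<0$, or there is a first time $\tau(d)\ge\tau_0$ at which $I_+=1$. In the second case, $f_d$ satisfies (T1) and (T2) strictly up to a slightly later time.

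Suppose that the second case occurs for all $\|d\|\le1$. By Lemma~\ref{lem:integral}, $I_+'(\tau(d))>0$. Together with continuous dependence on the data, this shows that $\tau(d)$ is continuous. If $\|d\|=1$, then $\tau(d)=\tau_0$. Hence
\[
d\longmapsto e^{N\tau(d)}\,\Pi\ep(\tau(d))
\]
is a continuous retraction of the closed unit ball of $\mathcal H$ onto its boundary, which contradicts Brouwer's theorem.

We may therefore fix $d$ such that $f=f_d$ is trapped up to time $0$. Then \eqref{e:est5} gives Theorem~\ref{thm:main2}(3), shows that $f$ is bounded away from $o$, and gives the upper bound in \eqref{e:rate}, because $\frac q{2j}=\frac k{j\mu}$. Theorem~\ref{thm:main2}(1) follows from \eqref{e:est1}, \eqref{e:zone} and Lemma~\ref{lem:approx}.

\smallskip
\noindent\textbf{Step 2: shape of the peak.} Let $\theta<1<\theta'$. We repeat Step 2 of the proof of Lemma~\ref{lem:pointwise} for the functions $f-S^+_\theta$ and $S^-_{\theta'}-f$ on $\Gamma\cap\{t\ge t'\}$. If $t'$ is close enough to $0$, then Lemma~\ref{lem:S} applies, and \eqref{e:inflow} holds with $1-2^{-\mu}$ replaced by $1-\theta^\mu$ and by $(\theta')^\mu-1$, respectively. The slice $\Gamma\cap\{t=t'\}$ is compact, and $B_3$ is positive on it. Hence, for a constant $C'$ depending on $\theta$ and $\theta'$,
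\[
S^-_{\theta'}-C'B_3\le f\le S^+_\theta+C'B_3\qquad\text{on }\Gamma\cap\{t\ge t'\}.
\]
Consider a region where $|y|$ and $|\log(|z|^q/\si)|$ are bounded. For $t$ near $0$ it lies in $\Gamma$, and $\si^\al B_3=o(1)$ there by \eqref{e:K}. Letting $t\to0$ and then $\theta,\theta'\to1$, we find
\begin{equation}\label{e:peak}
\si^\al f-v\Big(y,\log\frac{|z|^q}\si\Big)\to0
\end{equation}
uniformly in every such region.

\smallskip
\noindent\textbf{Step 3: the eternal limit and the lower bound.} Let $f_{z_0}(x',z,t)$ be the rescaled function in Theorem~\ref{thm:main2}(2), with $T=0$. At the point where $f$ is evaluated, locally uniformly in $(x',z,t)$,
\[
\si=-\ld^2t+O(\ld|z_0|^{2j-1})=\ld^2(-t+o(1)),\qquad |z_0+\ld z|^q=\ld^2(1+o(1)),
\]
because $2<q<4j-2$. So \eqref{e:peak} gives $f_{z_0}\to V$ locally uniformly in $\{t<0\}$.

The function $f_{z_0}$ is defined up to time $|z_0|^{2j-q}$, which tends to $+\infty$. By \eqref{e:est5}, it is bounded by a fixed constant for $|z|\le|z_0|/(2\ld)$. The rescaled metrics converge to the Euclidean one. Thus every sequence $z_0\to0$ has a subsequence along which $f_{z_0}$ converges to a bounded solution on $\R^n\times\R$. This limit equals $V$ for $t<0$, and hence for all $t$ by uniqueness. This proves Theorem~\ref{thm:main2}(2).

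Finally, given $t$ close to $0$, choose $z_0$ with $|z_0|^{2j}=-t$. Then
\[
\|f(\cdot,t)\|_\infty\ge f(0,z_0,t)=\big(V(0,0)+o(1)\big)|t|^{-\frac{\al q}{2j}}.
\]
After translating time by $T=|t_0|$, this is the lower bound in \eqref{e:rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
If $p\ge p_{JL}(n)$, Theorem~\ref{thm:main1} applies. Otherwise, take $V$ from Lemma~\ref{lem:V} with $m=n$. For $i\ge1$, set $t_i=-\frac1{i+1}$ and
\[
V_i(x,t)=|t_i|^{-2\al}V\Big(\frac x{|t_i|},\frac{t-t_i}{|t_i|^2}\Big),\qquad -1\le t\le0 .
\]
Each $V_i$ is a bounded solution which tends to zero as $|x|\to\infty$, uniformly in $t$. Since $V<W$, we have $V_i\le C(t_i-t)^{-\al}$ for $t<t_i$. Hence $\sup_i\|V_i(\cdot,t)\|_\infty$ is locally bounded on $[-1,0)$.

Starting from $f_1=V_1$, we construct bounded solutions $f_i$ on $\R^n\times[-1,0]$ which vanish uniformly at spatial infinity. Given $f_{i-1}$, the sum $f_{i-1}+V_i(\cdot-x_i,\cdot)$ solves the equation up to an error that tends to zero uniformly as $|x_i|\to\infty$. Let $f_i$ be the solution which agrees with this sum at $t=-1$. By Gronwall's inequality, for $|x_i|$ large it exists in $C_0(\R^n)$ up to $t=0$ and is uniformly close to the sum. We choose $|x_i|$ so large that
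\[
\|f_i(\cdot,t)\|_\infty\le\max\big\{\|f_{i-1}(\cdot,t)\|_\infty,\ \|V_i(\cdot,t)\|_\infty\big\}+2^{-i}.
\]
By comparison, $f_i\ge f_{i-1}$ and $f_i\ge V_i(\cdot-x_i,\cdot)$. The increasing limit $f$ is therefore a positive solution, bounded on $\R^n\times[-1,t]$ for each $t<0$, and
\[
|t_i|^\al\|f(\cdot,t_i)\|_\infty\ge V(0,0)|t_i|^{-\al}\to\infty .
\]
So $f$ blows up at time $0$, and the blow-up is of type II.
\end{proof}

\end{document}
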